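\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem*{introdefinition}{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ev}{ev}

\title[Birational actions of direct products]{On birational actions of direct products and the embedding of branch groups into Cremona groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14E07; Secondary 20E08, 20F65, 57K20}
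\keywords{Cremona group, direct product, branch group, Thompson's group, mapping class group}

\begin{document}
\begin{abstract}
We prove that if a direct product of $n$ finitely generated groups, none of them virtually abelian, acts faithfully by birational transformations on a variety $X$ in characteristic zero, then $\dim X \geq n$.
This bound is sharp.
It implies that no finitely generated branch group embeds into a Cremona group in characteristic zero, and the method excludes Thompson's group $F$ in every characteristic.
A variant gives the lower bound $3g-3$ for finite index subgroups of the mapping class group of genus $g$.
\end{abstract}
\maketitle

\section*{Introduction}

Let $k$ be an algebraically closed field and let $X$ be a \emph{variety}, that is, an integral separated scheme of finite type over $k$.
The birational transformations of $X$ form a group $\Bir(X)$, which we identify with the group of $k$-automorphisms of the function field $k(X)$.
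For $X = \PP^d$ it is the \emph{Cremona group} $\Cr_d(k)$.
Every group that is linear over $k$ embeds into a Cremona group, and so do some non-linear groups, such as the automorphism groups of free groups of finite rank at least $3$; see \cite{Popov21}.
A problem going back to Cantat asks which finitely generated groups arise in this way; see \cite{Cornulier13}.
Its quantitative form asks for the smallest dimension in which a given group acts faithfully.

For surfaces a great deal is known \cite{Cantat11}.
In arbitrary dimension there are only a few obstructions.
Cornulier \cite{Cornulier13} showed that finitely generated subgroups of Cremona groups are sofic and have solvable word problem.
In characteristic zero their finite subgroups have bounded order, by work of Prokhorov and Shramov \cite{PS14} and Birkar \cite{Birkar21}.
Cantat and Xie \cite{CX18} developed a $p$-adic method, which gives dimension bounds for groups of automorphisms and for birational actions of groups with property $(\mathrm{T})$.
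Groups with property FW reduce to the case of automorphisms \cite{Cornulier20,LU21}.
Finally, the virtual derived length of nilpotent and polycyclic subgroups is bounded in terms of the dimension \cite{Abboud23,Golota26,Optimal26}.

For linear groups there is a further, very effective obstruction: they cannot contain direct products of arbitrarily many non-abelian groups.
This is how Ab\'{e}rt \cite{Abert06} proved that branch groups are not linear.
The purpose of this note is to establish such an obstruction for birational transformations in every dimension.
We begin with two applications to the embedding problem.

\begin{theorem}\label{thm:branch}
Let $X$ be a variety over $k$.
\begin{enumerate}
\item If $k$ has characteristic zero, then $\Bir(X)$ contains no finitely generated branch group.
\item In every characteristic, $\Bir(X)$ contains no copy of Thompson's group $F$.
\end{enumerate}
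\end{theorem}

Branch groups with arbitrarily large finite subgroups, such as Grigorchuk's group, are already excluded in characteristic zero by \cite{PS14,Birkar21}.
That argument says nothing about virtually torsion-free branch groups or about $F$.
Cornulier \cite{Cornulier13} expected groups like $F$, which violate the Tits alternative, not to embed into any Cremona group, and he lists $F$ among the test cases for his approach.
To the best of our knowledge both assertions were open.

Kionke and Schesler \cite[Theorems 2 and 3]{KS23} found the sharp form of Ab\'{e}rt's obstruction: a faithful linear representation of a product of $n$ non-abelian groups has dimension at least $n+1$.
Their proof, which builds on \cite{Abert06,CR09}, turns the commutator into a symplectic form and observes that the operators annihilating a generic vector form an isotropic subspace.
Our main result is obtained by applying this idea to vector fields.

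\begin{theorem}\label{thm:products}
Let $X$ be a variety in characteristic zero and let $G_1,\dots,G_n$ be finitely generated subgroups of $\Bir(X)$ that commute with each other.
If none of them is virtually abelian, then $\dim X \geq n$.
\end{theorem}

The bound is attained for every $n$, since a product of $n$ subgroups of $\PGL_2(k)$ acts faithfully on $(\PP^1)^n$.
For instance, a product of $n$ non-abelian free groups of finite rank embeds into $\Cr_d(k)$ if and only if $d \geq n$.
It would not suffice to assume that the $G_i$ are non-abelian, because every finite group acts faithfully on some curve.
Theorem \ref{thm:products} also excludes the wreath products $H \wr \Z$ with $H$ finitely generated and not virtually abelian.
We do not know whether it holds in positive characteristic.

For groups of automorphisms the vector fields are supplied by the $p$-adic method.
The difficulty is that a group of birational transformations need not act by automorphisms on any model of $X$.
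Our main new tool is Proposition \ref{prop:descent}.
It shows that if a finitely generated group has no such model, then every group commuting with it acts, almost faithfully, on a variety of smaller dimension.

The symplectic argument needs only part of the commutation relations of a direct product.
This leads to better bounds for the mapping class group $\Mod(S_{g,m})$ of the orientable surface of genus $g$ with $m$ punctures.

\begin{theorem}\label{thm:mcg}
Let $X$ be a variety in characteristic zero.
\begin{enumerate}
\item Let $a_1,\dots,a_n,b_1,\dots,b_n \in \Bir(X)$.
Suppose that $a_i$ commutes with $a_j$ and $b_j$ whenever $i \neq j$, and that each $\langle a_i,b_i\rangle$ is free of rank two.
Then $\dim X \geq n$.
\item If a finite index subgroup of $\Mod(S_{g,m})$ embeds into $\Bir(X)$, then $\dim X \geq 3g-3+m$.
\end{enumerate}
\end{theorem}

For closed surfaces Cantat and Xie \cite{CX18} obtained the lower bound $2g-1$ for actions by automorphisms.
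The $\SL_2$-character variety gives the upper bound $6g-6$ when $g \geq 3$.
Popov \cite{Popov21} considered the least $d$ such that the braid group on $n$ strands embeds into $\Cr_d(k)$, and his construction gives $d \leq 3n$.
The pure braid group contains a copy of a finite index subgroup of $\Mod(S_{0,n+1})$, so Theorem \ref{thm:mcg} gives $d \geq n-2$.
Thus this rank grows linearly in $n$.
We do not determine the exact minimal dimension in either case.

\section{Branch groups do not embed into Cremona groups}

In this section the characteristic of $k$ is arbitrary unless stated otherwise.

\begin{introdefinition}
A subgroup $A \leq \Bir(X)$ is \emph{regularizable} if there is a variety $Y$ with $k(Y) = k(X)$ on which $A$ acts by automorphisms.
\end{introdefinition}

\begin{proposition}\label{prop:descent}
Let $A$ and $B$ be subgroups of $\Bir(X)$ that commute with each other.
Suppose that $A$ is finitely generated and not regularizable.
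Then there are a variety $W$ with $\dim W < \dim X$, a finite index subgroup $B_0 \leq B$, and a homomorphism $\rho \colon B_0 \to \Bir(W)$ that is injective on $[B_0,B_0]$.
\end{proposition}

We use the following construction of Cornulier \cite[\S 2]{Cornulier20}.
By gluing copies of $X$ along open subsets one obtains an integral scheme $\widehat{X}$, locally of finite type over $k$, that contains $X$ as an open subset and on which $\Bir(X)$ acts by automorphisms, extending its birational action on $X$.
In general $\widehat{X}$ is neither separated nor noetherian.

By a point we mean a point of the scheme.
The \emph{dimension} of a point $w$ is the transcendence degree over $k$ of its residue field $\kappa(w)$.
Every other point in the closure of $w$ has smaller dimension.
We call an open subset of $\widehat{X}$ \emph{small} if it is non-empty and quasi-compact.
Small sets are noetherian, and translates, finite unions and non-empty open subsets of small sets are small.

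If $A$ preserves a small set $U$, then $A$ is regularizable; compare \cite[\S\S 3, 5]{Cornulier20}.
Indeed, let $\Delta \subseteq U \times U$ be the diagonal and let $Z$ be the closure in $U$ of the first projection of $\overline{\Delta} \setminus \Delta$.
Then $Z$ is $A$-invariant and $\dim Z < \dim X$.
The open set $U \setminus Z$ has closed diagonal, so it is a variety on which $A$ acts.

\begin{proof}[Proof of Proposition \ref{prop:descent}]
The first step adapts the induction in \cite{Cornulier20}, and the third is a classical argument from the theory of ends.
Fix a finite symmetric generating set $S$ of $A$.
For a small set $U$ put
\[
	\partial U = \{x \in U \mid sx \notin U \text{ for some } s \in S\}.
\]
This is a proper closed subset of $U$.
It is non-empty, as $A$ is not regularizable.
We say that $U$ \emph{splits} an $A$-orbit if the orbit meets both $U$ and its complement, or equivalently, if it meets $\partial U$.
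Let $e(U) < \dim X$ be the largest dimension of a point of $\partial U$.
Only finitely many points of $\partial U$ have this dimension.
Hence the number $r(U)$ of orbits of dimension $e(U)$ that are split by $U$ is finite.
Choose $U$ such that $(e(U),r(U))$ is lexicographically minimal.
Put $e = e(U)$, and let $\Omega$ be the finite non-empty set of orbits of dimension $e$ that are split by $U$.

\smallskip
\noindent\emph{Step 1: Every $O \in \Omega$ is dense in $\widehat{X}$, and both $O \cap U$ and $O \setminus U$ are infinite.}

Otherwise we define a small set $U'$ as follows.
If $O$ is not dense, let $U' = U \setminus \overline{O}$, and note that $\overline{O}$ is $A$-invariant.
If $O \cap U$ is finite, let $U' = U \setminus \overline{O \cap U}$; this removes no point of dimension at least $e$ outside $O$.
If $O \setminus U$ is finite, let $U'$ be a finite union of $A$-translates of $U$ that contains $U$ and $O$.
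In each case $U'$ does not split $O$, and every orbit of dimension at least $e$ that is split by $U'$ is also split by $U$.
This contradicts the choice of $U$.

\smallskip
\noindent\emph{Step 2: Let $O$ be a dense $A$-orbit of dimension $e$ and let $U_1,U_2$ be small sets with $e(U_1) = e(U_2) = e$.
Then $D = O \cap (U_1 \setminus U_2)$ is finite.}

The sets $O \cap \partial U_i$ are finite, so $sD$ and $D$ have finite symmetric difference for every $s \in S$.
Since $D$ lies in the noetherian space $U_1$, its closure in $\widehat{X}$ has finitely many irreducible components.
Let $Z$ be the union of those whose generic point has dimension larger than $e$.
Adding or removing finitely many points of dimension $e$ in $D$ does not change $Z$.
Therefore $sZ = Z$ for all $s \in S$.
Moreover $Z \neq \widehat{X}$, because $Z$ is disjoint from $U_2$.
As $O$ is a dense orbit, it cannot meet $Z$.
So $D$ is covered by the remaining components, and each of these contains at most one point of dimension $e$.

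\smallskip
Now let $b \in B$.
Since $b$ commutes with $A$, it permutes the $A$-orbits and satisfies $\partial(bU) = b\,\partial U$.
Let $O \in \Omega$.
By Step 1, $bO$ is a dense orbit and $bO \cap bU$ is an infinite subset of $bO$ with infinite complement.
By Step 2, applied to $U$ and $bU$ in both orders, the same holds for $bO \cap U$.
Thus $bO \in \Omega$, and $B$ permutes the finite set $\Omega$.

Fix $O \in \Omega$ and let $B_1$ be its stabilizer, which has finite index in $B$.
Let $Q$ be the group of permutations of $O$ induced by $B_1$, and put $M = O \cap U$.
By Step 2, the sets $qM$ and $M$ have finite symmetric difference for all $q \in Q$.
Consequently
\[
	\chi(q) = |qM \setminus M| - |M \setminus qM|
\]
defines a homomorphism $\chi \colon Q \to \Z$.

\smallskip
\noindent\emph{Step 3: The kernel of $\chi$ is finite.}

Consider the connected graph with vertex set $O$ and edges $\{x,sx\}$ for $x \in O$ and $s \in S$.
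The group $Q$ acts on it by automorphisms.
It acts freely on $O$, since it commutes with the transitive action of $A$.
The set of edges between $M$ and $O \setminus M$ is finite and non-empty.
Choose a finite connected set of vertices $C$ that contains all their endpoints.
By freeness, all but finitely many $q \in Q$ satisfy $qC \cap C = \emptyset$.
We show that $\chi(q) \neq 0$ for every such $q$.

The connected set $qC$ lies in one set $N \in \{M, O \setminus M\}$.
Likewise $C$ lies in one set $N' \in \{qM, O \setminus qM\}$.
An edge leaving $O \setminus (N \cup N')$ would have both endpoints in $C$ or both in $qC$, which is impossible as $C \cup qC \subseteq N \cup N'$.
Since the graph is connected, $O \setminus (N \cup N')$ is empty.
So one of the four sets
\[
	M \cap qM, \qquad M \setminus qM, \qquad qM \setminus M, \qquad O \setminus (M \cup qM)
\]
is empty.
The first and the last are infinite, because $M$ and $O \setminus M$ are infinite and $qM$ differs from $M$ by a finite set.
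Hence $M \subseteq qM$ or $qM \subseteq M$.
The edges leaving $M$ lie in $C$ and those leaving $qM$ lie in $qC$, so $M \neq qM$.
Thus $\chi(q) \neq 0$.

\smallskip
\noindent\emph{Step 4: Construction of $\rho$.}

By Step 3 there is an element $q \in Q$, trivial or of infinite order, such that $\langle q \rangle$ has finite index in $Q$.
Let $B_0$ be the preimage of $\langle q \rangle$ in $B_1$.
There is a homomorphism $\nu \colon B_0 \to \Z$ such that every $b \in B_0$ acts on $O$ as $q^{\nu(b)}$.
Fix $w \in O$ and choose $t \in A$ with $tw = qw$.
Since $t$ commutes with $q$, we have $t^j w = q^j w$ for all $j \in \Z$.
Therefore $b \mapsto b\,t^{-\nu(b)}$ is a homomorphism from $B_0$ to the stabilizer of $w$ in $\Bir(X)$.
This stabilizer acts on $\kappa(w)$, which is the function field of a variety $W$ of dimension $e < \dim X$.
We obtain a homomorphism $\rho \colon B_0 \to \Bir(W)$.

Let $c \in [B_0,B_0]$ lie in the kernel of $\rho$.
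Then $\nu(c) = 0$, so $c$ itself fixes $w$ and acts trivially on $\kappa(w)$.
As $c$ commutes with $A$, the same is true for every point of $O$.
Thus, for $f \in k(X)$, the function $c(f) - f$ vanishes at every point of $O$ at which $f$ is regular.
These points are dense in $\widehat{X}$.
Hence $c(f) = f$ for all $f$, and $c = 1$.
\end{proof}

We now deduce Theorem \ref{thm:branch}.
The first assertion relies on Theorem \ref{thm:products}, whose proof in the next section does not use it.
All we need from the definition of a branch group \cite[Definition 1.1]{BGS03} is that it is infinite and that, for arbitrarily large $n$, it has a finite index subgroup that is a direct product of $n$ pairwise isomorphic groups.

\begin{proof}[Proof of Theorem \ref{thm:branch}]
Let $G \leq \Bir(X)$ be a finitely generated branch group, in characteristic zero.
Choose a finite index subgroup $G_1 \times \dots \times G_n$ with pairwise isomorphic factors and $n > \dim X$.
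The factors are finitely generated, so by Theorem \ref{thm:products} they are virtually abelian.
Then $G$ is virtually $\Z^h$ for some $h \geq 1$, and $n$ divides $h$.
This is impossible, since $n$ can be taken arbitrarily large.

For the second assertion we use that $F$ is finitely generated and contains $F \times F$, and that $[F,F]$ is an infinite simple group containing a copy of $F$; see \cite{CFP96}.
In particular every finite index subgroup of $F$ contains $[F,F]$, and $F$ is not residually finite.
Suppose that $F$ embeds into $\Bir(X)$, with $\dim X$ minimal.
Then $\Bir(X)$ contains commuting subgroups $A$ and $B$ isomorphic to $F$.
By a theorem of Bass and Lubotzky \cite{BL83}, every finitely generated group of automorphisms of a variety is residually finite.
So $A$ is not regularizable, and Proposition \ref{prop:descent} provides $W$, $B_0$ and $\rho$.
The group $B_0$ contains the perfect group $[B,B]$, and hence so does $[B_0,B_0]$.
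Therefore $\rho$ embeds a copy of $F$ into $\Bir(W)$, contrary to the minimality of $\dim X$.
\end{proof}

\section{Lower bounds for the dimension of birational actions of direct products}

From now on $k$ has characteristic zero and $d = \dim X$.
For a prime $p$ let $T = \Q_p\langle z_1,\dots,z_d\rangle$ be the Tate algebra, consisting of the power series whose coefficients tend to zero.
It is a Banach algebra with unit ball $T^\circ = \Z_p\langle z_1,\dots,z_d\rangle$.
A \emph{vector field} is a continuous $\Q_p$-linear derivation $\theta$ of $T$.
Since polynomials are dense in $T$, it satisfies $\theta = \sum_j \theta(z_j)\, \partial/\partial z_j$.

The first lemma is the $p$-adic method of \cite{BL83,Bell06,Poonen14,CX18}.
We include the proof because our groups act on different models of $X$.

\begin{lemma}\label{lem:padic}
Let $d \geq 1$ and let $A_1,\dots,A_r$ be finitely generated regularizable subgroups of $\Bir(X)$.
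There are a prime $p$, a subgroup $H \leq \Bir(X)$, and a vector field $\log h$ for every $h \in H$, such that
\begin{enumerate}
\item $H \cap A_i$ has finite index in $A_i$ for all $i$, and
\item $g,h \in H$ commute if and only if $[\log g,\log h] = 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y_i$ be a model of $X$ on which $A_i$ acts by automorphisms.
Choose a smooth affine variety $X_0$ that is an open subset of every $Y_i$, compatibly with the identifications of function fields, and choose a point $x \in X_0(k)$.
These data, together with finite symmetric generating sets of the $A_i$, are defined over a finitely generated subring $R \subseteq k$.
After inverting an element of $R$ we thus have flat separated $R$-schemes $\mathcal{Y}_i$ of finite type with an action of $A_i$, a smooth affine $R$-scheme $\mathcal{X}$ that is open in every $\mathcal{Y}_i$, and a section $x \in \mathcal{X}(R)$.
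By Cassels' theorem \cite{Cassels76}, a finitely generated domain of characteristic zero embeds into $\Z_p$ for infinitely many primes $p$.
Fix an embedding $R \subseteq \Z_p$ with $p$ odd.

Let $\bar{x} \in \mathcal{X}(\F_p)$ be the reduction of $x$ and let $\mathcal{O}$ be the local ring of $\mathcal{X} \otimes_R \Z_p$ at $\bar{x}$.
The group $G = \langle A_1,\dots,A_r\rangle$ consists of birational transformations defined over $\Frac(R)$.
Extending scalars to $\Q_p$, we see that it acts faithfully on $\Frac(\mathcal{O})$.
Let $H_1 \leq G$ be the stabilizer of the subring $\mathcal{O}$.
The group $A_i$ permutes the finite set $\mathcal{Y}_i(\F_p)$, and its elements fixing $\bar{x}$ lie in $H_1$.
So $H_1 \cap A_i$ has finite index in $A_i$.

By smoothness the completion of $\mathcal{O}$ is $\Z_p[[t_1,\dots,t_d]]$, and $H_1$ acts faithfully on it by continuous $\Z_p$-algebra automorphisms.
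Embed this ring into $T^\circ$ by $t_j \mapsto pz_j$.
If $h \in H_1$ sends $t_j$ to $f_j(t)$, then $f_j(0) \in p\Z_p$.
Hence $h$ extends uniquely to a continuous automorphism of $T^\circ$, namely by $z_j \mapsto f_j(pz)/p$.
Modulo $p$ this substitution is affine linear.
Therefore the kernel $H$ of the action of $H_1$ on $T^\circ/pT^\circ$ has finite index in $H_1$, which proves (1).

Every $h \in H$ acts on $T$ as an operator with $\|h-1\| \leq 1/p$.
As $p$ is odd, the series $\log h = \sum_{j \geq 1} (-1)^{j+1}(h-1)^j/j$ converges and $h = \exp(\log h)$.
This gives (2).
It also shows that $h^{p^j} \to 1$ and $(h^{p^j}-1)/p^j \to \log h$ as $j \to \infty$.
Passing to the limit along $m = p^j$ in
\[
	\frac{h^m(ff') - ff'}{m} = h^m(f)\,\frac{h^m(f')-f'}{m} + f'\,\frac{h^m(f)-f}{m}
\]
shows that $\log h$ is a derivation.
\end{proof}

The second lemma is the argument of Kionke and Schesler \cite[proof of Theorem 2]{KS23}.
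Evaluation of a vector field at a point takes the place of applying a matrix to a vector.
Note that the $\eta_i$ are not required to commute.

\begin{lemma}\label{lem:isotropic}
Let $\xi_1,\dots,\xi_n,\eta_1,\dots,\eta_n$ be vector fields such that $[\xi_i,\xi_j] = [\xi_i,\eta_j] = 0$ for $i \neq j$ and $[\xi_i,\eta_i] \neq 0$ for all $i$.
Then $d \geq n$.
\end{lemma}

\begin{proof}
For $v \in \Z_p^d$ and a vector field $\theta$ put $\ev_v(\theta) = (\theta(z_1)(v),\dots,\theta(z_d)(v)) \in \Q_p^d$.
The ring $T$ is a domain, and a non-zero element of $T$ does not vanish identically on $\Z_p^d$.
So we can choose $v$ with $\ev_v([\xi_i,\eta_i]) \neq 0$ for all $i$.
Since $\Q_p$ is infinite, there is a linear form $\alpha$ on $\Q_p^d$ that vanishes on none of these $n$ vectors.

For $u \in \Q_p^{2n}$ write $\theta_u = \sum_{i=1}^n (u_i\xi_i + u_{n+i}\eta_i)$, and consider the alternating form
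\[
	\beta(u,u') = \alpha\bigl(\ev_v([\theta_u,\theta_{u'}])\bigr)
\]
on $\Q_p^{2n}$.
Its matrix has the shape $\left(\begin{smallmatrix} 0 & D \\ -D & * \end{smallmatrix}\right)$ with $D$ diagonal and invertible.
Thus $\beta$ is non-degenerate.
The formula
\[
	[\theta,\theta'](z_l) = \sum_{j=1}^d \Bigl(\theta(z_j)\,\frac{\partial\, \theta'(z_l)}{\partial z_j} - \theta'(z_j)\,\frac{\partial\, \theta(z_l)}{\partial z_j}\Bigr)
\]
shows that the bracket of two vector fields vanishing at $v$ vanishes at $v$.
Hence the kernel of the linear map $\Q_p^{2n} \to \Q_p^d$, $u \mapsto \ev_v(\theta_u)$, is totally isotropic.
Its dimension is at most $n$, so the image has dimension at least $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:products}]
We use induction on $d$.
If $d = 0$, then $\Bir(X)$ is trivial and $n = 0$.
Let $d \geq 1$.

Suppose first that one of the groups, say $G_1$, is not regularizable.
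Apply Proposition \ref{prop:descent} to $A = G_1$ and $B = \langle G_2,\dots,G_n\rangle$.
The subgroups $\rho(G_i \cap B_0)$ of $\Bir(W)$, for $2 \leq i \leq n$, are finitely generated and commute with each other.
If one of them were virtually abelian, then some finite index subgroup $L \leq G_i \cap B_0$ would satisfy $[L,L] \subseteq \ker\rho \cap [B_0,B_0] = 1$, and $G_i$ would be virtually abelian.
By induction we get $n-1 \leq \dim W \leq d-1$.

Suppose now that every $G_i$ is regularizable, and apply Lemma \ref{lem:padic} to $G_1,\dots,G_n$.
The group $H \cap G_i$ has finite index in $G_i$, so it contains two elements $a_i,b_i$ that do not commute.
The vector fields $\xi_i = \log a_i$ and $\eta_i = \log b_i$ satisfy the assumptions of Lemma \ref{lem:isotropic}, and therefore $d \geq n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mcg}]
We prove (1) by induction on $d$, the case $d = 0$ being trivial again.
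Suppose that one of the groups $\langle a_i \rangle$, say $\langle a_1 \rangle$, is not regularizable.
Apply Proposition \ref{prop:descent} to $A = \langle a_1 \rangle$ and $B = \langle a_i,b_i \mid i \geq 2\rangle$.
Choose $N \geq 1$ such that $L_i = \langle a_i^N,b_i^N \rangle$ lies in $B_0$ for all $i \geq 2$.
The normal subgroup $L_i \cap \ker\rho$ of $L_i$ meets $[L_i,L_i]$ trivially, so it is central.
It is therefore trivial, as $L_i$ is free of rank two.
Hence the elements $\rho(a_i^N)$ and $\rho(b_i^N)$ with $i \geq 2$ satisfy the assumptions of (1) in $\Bir(W)$, and $n-1 \leq \dim W \leq d-1$.

Suppose now that every $\langle a_i \rangle$ is regularizable.
Put $c_i = b_i a_i b_i^{-1}$.
Being conjugate to $\langle a_i \rangle$, the group $\langle c_i \rangle$ is regularizable as well.
Apply Lemma \ref{lem:padic} to these $2n$ cyclic groups and choose $N \geq 1$ with $a_i^N,c_i^N \in H$ for all $i$.
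For $i \neq j$ the element $a_i$ commutes with $a_j$ and $c_j$.
On the other hand, $a_i^N$ and $c_i^N$ do not commute in the free group $\langle a_i,b_i\rangle$.
Lemma \ref{lem:isotropic}, applied to $\xi_i = \log a_i^N$ and $\eta_i = \log c_i^N$, yields $d \geq n$.

For (2), let $\Gamma$ be the finite index subgroup in question and put $n = 3g-3+m$.
We may assume that $n \geq 1$.
Choose a pants decomposition $\gamma_1,\dots,\gamma_n$ of $S_{g,m}$.
After cutting along all $\gamma_j$ with $j \neq i$, the curve $\gamma_i$ lies in a one-holed torus or a four-holed sphere.
So there is a simple closed curve $\delta_i$ that meets $\gamma_i$ essentially and is disjoint from the other $\gamma_j$.
Dehn twists about disjoint curves commute, and sufficiently high powers of the twists about two essentially intersecting curves generate a free group of rank two; see \cite[\S 3.5]{FM12}.
Choose a large $N$ such that the $N$-th powers $a_i$ and $b_i$ of the twists about $\gamma_i$ and $\delta_i$ all lie in $\Gamma$.
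Then (1) applies.
\end{proof}

\end{document}
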